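\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\ALGB}{\mathrm{ALG}^{\mathrm{batch}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\hs}{\hat{s}}
\DeclareMathOperator{\diam}{diam}

\title{The Deterministic Competitive Ratio of\\ Online $k$-Page Migration Is $\Theta(k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{$k$-page migration problem}, $k$ copies of a page are kept in a metric space. A request costs its distance to the nearest copy, and moving a copy costs $D$ times the distance. The best explicit deterministic algorithm, given by Bartal, Charikar and Indyk in 1997, is $O(k^2)$-competitive, and a recently announced $k$-server result implies that an $O(k\log^2k)$-competitive one exists. We give a deterministic polynomial-time algorithm that is $O(k)$-competitive for every metric space and every $D$. This is optimal up to a constant factor. We obtain the same bound for online clustering with movement cost under any monotone norm, where a deterministic $O(k)$ ratio was known only on the line. The algorithm follows a solution computed for a surrogate of the input, as algorithms with predictions do, but it builds the surrogate itself.
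\end{abstract}

\section{Introduction}

Many online problems ask when a series of small payments justifies one expensive change of state. A basic example is \emph{page migration}~\cite{BS89}. A page sits at a point of a metric space, each request pays its distance to the page, and the page can be moved at $D$ times the distance. Constant competitive ratios have long been known for this problem~\cite{ABF93,Wes94,BCI01,BBM17}.

This paper is about the version with $k$ copies of the page, called \emph{$k$-page migration}~\cite{BCI01}. It is the $k$-server problem with excursions~\cite{MMS90} in which excursion costs are proportional to distances. From the $k$-server problem it inherits a lower bound of $k$ for deterministic algorithms. Bartal, Charikar and Indyk~\cite{BCI01} turned any $c$-competitive $k$-server algorithm into a randomized $O(c)$-competitive and a deterministic $O(c^2)$-competitive algorithm for $k$-page migration. With the work function algorithm~\cite{KP95}, the deterministic ratio is $O(k^2)$. Whether $O(k)$ is possible has remained open; see, e.g., the open problems in~\cite[Section~6]{FKMM19}.

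The recent progress on the $k$-server problem does not close this gap. The proof of the $k$-server conjecture~\cite{CKZ26} improves only the constant in the $O(k^2)$ bound. Bubeck, Rabani and Sellke~\cite{BRS21} observed that, by the derandomization theorem of~\cite{BBKTW94}, the deterministic ratio is at most $O(k)$ times the randomized $k$-server ratio. With the $O(\log^2k)$ bound announced in~\cite{OAI26}, this shows non-constructively that the ratio is $O(k\log^2k)$. That route cannot reach $O(k)$, because the randomized $k$-server ratio grows with $k$.

Our use of a surrogate input is loosely inspired by the work of Indyk, Mallmann-Trenn, Mitrovi\'c and Rubinfeld~\cite{IMMR20} on migrating a single page with machine-learned advice. Their algorithm serves the true sequence $s$ by following a solution computed for a predicted sequence $\hs$. Their analysis evaluates the optimal trajectory for $s$ on $\hs$ and compares the two sequences in windows of $O(D)$ requests. The discrepancy is a small fraction of the very costs being bounded, so it can be absorbed. We show that following a surrogate is useful even when no prediction is available, because a suitable $\hs$ can be constructed online and deterministically.

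\paragraph{Our results}
We give a deterministic algorithm for $k$-page migration whose cost is at most $O(k)\cdot\OPT$, with no additive term, for every metric space and every $D\ge1$ (\cref{thm:main}). Hence the deterministic competitive ratio is $\Theta(k)$ on every metric space with more than $k$ points. The algorithm runs in polynomial time. The proof of the upper bound is self-contained and does not use~\cite{CKZ26} or~\cite{OAI26}. Our constant is large, and we have not tried to optimize it.

The algorithm also gives deterministic $O(k)$ ratios, on every metric space, for three more general problems (\cref{thm:general}). In the first, each request has its own concave cost function. The other two are versions of \emph{online clustering with movement cost}, introduced by Coester, Huang and Mitzenmacher~\cite{CHM26}, where a whole set of points arrives in each round.
\begin{itemize}
\item The cost of a round may be any monotone norm of the distances from the points to their nearest centers. Here~\cite{CHM26} gives a randomized $O(k)$ ratio and a non-constructive deterministic $O(k^2)$ ratio. It gives a deterministic $O(k)$ ratio on the line, and for the $\ell_\infty$ norm.
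\item The cost of a round may be an $\ell_q$ norm of the cluster radii, such as their sum, where each solution chooses its own assignment of points to centers. For $q<\infty$, the upper bound of~\cite{CHM26} is specific to the line.
\end{itemize}
Our results do not cover convex costs such as squared distances.

\subsection{Related Work}

Optimal deterministic algorithms for special cases of $k$-page migration appear in~\cite{BCI01}. With weighted requests, the problem is called online $k$-median in~\cite{BRS21}. With batches of requests it is called facility reallocation~\cite{FKK21,CHM26}. The algorithms of~\cite{FKMM19} for servers of bounded speed use a $k$-page migration algorithm as a black box. If a request that is not visited costs a penalty independent of the distance, we get the $k$-server problem with rejection. For this special case of concave costs an $O(k)$ ratio was already known~\cite{BIN14}.

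Several of our tools come from earlier work. What we call the uncertainty of a point is the extended cost of Chrobak and Larmore~\cite{CL92}. Quasiconvexity and the duality lemma are due to Koutsoupias and Papadimitriou~\cite{KP95}. Koutsoupias~\cite{Kou99} bounded the extended cost by following each offline server separately. Our \cref{lem:variation} uses his argument, and the new observation is that it controls the \emph{total variation} of the uncertainty along any trajectory, even one that visits no request. Discounting the distance in the work function algorithm is a known device; see, e.g.,~\cite{Bur96}. Waiting for $D$ nearby requests before acting goes back to~\cite{BS89,ABF93}. In \cref{sec:general}, we take from~\cite{CHM26} the linearization of a norm and the choice of the best intermediate configuration of a round. The argument for radii follows the primal-dual method of~\cite{CP04}.

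\section{Preliminaries}
\label{sec:prelim}

\paragraph{$k$-Page Migration}
Fix a metric space $(X,d)$ and a real number $D\ge1$. A \emph{configuration} is a multiset of $k$ points, the positions of the $k$ pages. For a point $p$ and configurations $C,C'$, let $d(p,C)=\min_{x\in C}d(p,x)$, and let $d(C,C')$ be the minimum cost of a perfect matching between $C$ and $C'$. We write $C-x+p$ for $C$ with one copy of $x$ replaced by $p$.

All solutions start in the same configuration $A_0$. Requests $s_1,\dots,s_n\in X$ arrive online. After seeing $s_t$, the algorithm picks a configuration $A_t$ and pays $D\cdot d(A_{t-1},A_t)+d(s_t,A_t)$. The optimal offline cost is denoted by $\OPT$.

\begin{remark}\label{rem:order}
Part of the literature serves each request before moving, at cost $d(s_t,A_{t-1})$. This can only increase $\OPT$. We prove \cref{thm:main} for both conventions.
\end{remark}

\paragraph{Work Functions}
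Let $\hs=(\hs_1,\dots,\hs_m)$ be a sequence of points. Its \emph{work function} $w$ is the usual one of the $k$-server problem: $w(C)$ is the least total distance travelled by $k$ servers that start in $A_0$, visit $\hs_1,\dots,\hs_m$ in order, and end in $C$. There is no factor $D$ in this definition. Let $w^p$ be the work function obtained by appending $p$ to $\hs$. The next two lemmas are standard~\cite{CKPV91,KP95}. We include their proofs for completeness.

\begin{lemma}\label{lem:wf}
For all configurations $C,C'$ and all points $p$:
\begin{enumerate}[(a)]
\item $|w(C)-w(C')|\le d(C,C')$.
\item $w^p(C)=\min_{x\in C}\{w(C-x+p)+d(p,x)\}$. Hence $w(C)\le w^p(C)\le w(C)+2d(p,C)$.
\item For every $x\in C$ there is $x'\in C'$ with $w(C-x+x')+w(C'-x'+x)\le w(C)+w(C')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. For the other parts, form a bipartite graph. Its left vertices are the points of $A_0$ and $\hs_1,\dots,\hs_m$. Its right vertices are $\hs_1,\dots,\hs_m$ and the points of $C$, which we call terminals. Join every left vertex to every right vertex at cost equal to their distance, except that the left $\hs_j$ is joined to the right $\hs_{j'}$ only if $j<j'$. A perfect matching specifies the next stop of each server, so $w(C)$ is the minimum cost of a perfect matching.

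When $p$ is appended, its left copy must be matched to a terminal $x$, and its right copy behaves like a terminal at $p$. This gives the formula in (b). The two inequalities then follow from (a).

For (c), superimpose optimal matchings for $C$ and $C'$, keeping their terminals distinct. Terminals have degree one, and all other vertices have degree two. The alternating path from $x$ enters right vertices along edges of the second matching, so it ends at a terminal $x'\in C'$. Exchanging the edges of this path gives perfect matchings for $C-x+x'$ and $C'-x'+x$ with the same total cost.
\end{proof}

\begin{remark}\label{rem:compute}
Let $h_1,\dots,h_k$ be $1$-Lipschitz functions on $X$. To minimize $w(\{x_1,\dots,x_k\})+\sum_jh_j(x_j)$, give the edge from a left vertex $z$ to the $j$-th terminal the cost $\min_x\{d(z,x)+h_j(x)\}=h_j(z)$. Thus the minimum is attained, even if $X$ is infinite, and one minimum-cost matching finds it. The same holds if one of the $x_j$ is fixed. This covers the minima in \cref{def:e} and \cref{alg:main}.
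\end{remark}

\begin{definition}[Uncertainty]\label{def:e}
The \emph{uncertainty} of a point $p$ is $e(p)=\sup_C\{w^p(C)-w(C)\}\ge0$. We also define
\[
F(p)=\min_{C}\Big\{w(C)-\sum_{x\in C}d(p,x)\Big\},\qquad
G(p)=\min_{C\ni p}\Big\{w(C)-\sum_{x\in C}d(p,x)\Big\}.
\]
\end{definition}

\begin{lemma}\label{lem:e}
We have $e=G-F$. The function $e$ is $2$-Lipschitz, and $F$ and $G$ are $k$-Lipschitz. Moreover, $e(p)=0$ if $p$ is the last point of $\hs$, or if $\hs$ is empty and $p\in A_0$.
\end{lemma}
\begin{proof}
Let $\varphi(C)=w(C)-\sum_{x\in C}d(p,x)$. By \cref{lem:wf}(b),
\[
w^p(C)-w(C)=\min_{x\in C}\varphi(C-x+p)-\varphi(C).
\]
If $C$ minimizes $\varphi$, this is at least $G(p)-F(p)$. Conversely, let $C$ be arbitrary and let $C^*\ni p$ attain $G(p)$. The distance terms cancel in an exchange, so \cref{lem:wf}(c) gives $x\in C$ with $\varphi(C^*-p+x)+\varphi(C-x+p)\le\varphi(C^*)+\varphi(C)$. Hence $\varphi(C-x+p)-\varphi(C)\le G(p)-F(p)$, and so $e=G-F$.

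By \cref{lem:wf}(a,b), $w^p(C)$ is $2$-Lipschitz in $p$, and so is $e$. The function $F$ is a minimum of $k$-Lipschitz functions. To bound $G(p')$, use the configuration $C^*-p+p'$. The work function and each of the $k-1$ remaining distances change by at most $d(p,p')$. Finally, in the last two cases of the lemma, appending $p$ imposes no new constraint, so $w^p=w$.
\end{proof}

\paragraph{Notation}
A \emph{trajectory} $O$ consists of points $o_{i,t}$, for $i\in[k]$ and $0\le t\le n$, whose configurations $O_t=\{o_{1,t},\dots,o_{k,t}\}$ satisfy $O_0=A_0$. We write
\[
m_{i,t}=d(o_{i,t-1},o_{i,t}),\qquad M=\sum_{i,t}m_{i,t},\qquad y_t=d(s_t,O_t).
\]
For each $t$ we fix one page $i$ with $d(s_t,o_{i,t})=y_t$ and say that it \emph{serves} request $t$. Requests are identified with their indices.

\section{Proof Overview}

The proof has two parts. The first is an algorithm $\ALG$ for $k$-page migration, which we define and motivate in \cref{sec:overview-alg}. The second is a reduction from clustering to $\ALG$, outlined in \cref{sec:overview-batch}.

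\subsection{$\ALG$ and its surrogate sequence}
\label{sec:overview-alg}

We let each request carry a weight $c_t\in[0,D]$. For $k$-page migration, all weights are $1$. $\ALG$ (\cref{alg:main}) \emph{forwards} some of the requests to a surrogate sequence $\hs$, and follows a $k$-server solution for $\hs$. Let $w_t,e_t,F_t,G_t$ be the functions of \cref{sec:prelim} for the sequence $\hs$ at the end of step $t$. The \emph{level} of request $t$ is $\ell_t=e_{t-1}(s_t)$. Throughout the paper,
\[
\theta=\frac1{96k}.
\]

\begin{algorithm}[h]
\caption{$\ALG$, step $t$}\label{alg:main}
\textbf{Input} A request $s_t$ of weight $c_t\in[0,D]$.\\
\textbf{State} The sequence $\hs$ and a set $P$ of \emph{pending} requests, both initially empty.
\begin{algorithmic}[1]
\State $\ell_t\gets e_{t-1}(s_t)$ and $A_t\gets A_{t-1}$.
\If{$\ell_t>0$}
  \State Add $t$ to $P$, and let $B_t=\{\tau\in P: d(s_\tau,s_t)\le\theta\ell_t\}$.
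  \If{$\sum_{\tau\in B_t}c_\tau\ge D$}
    \State Append $s_t$ to $\hs$. \Comment{request $t$ is forwarded}
    \State Let $A_t$ be a configuration $C$ that minimizes $w_t(C)+\frac12d(A_{t-1},C)$.
  \EndIf
\EndIf
\State Remove from $P$ every $\tau$ with $\max_{\tau-1\le u\le t}e_u(s_\tau)>2\min_{\tau-1\le u\le t}e_u(s_\tau)$.
\end{algorithmic}
\end{algorithm}

In words, a request is forwarded when a small ball around it holds pending weight at least $D$. A request stops being pending once the uncertainty at its location has changed by more than a factor of two, in either direction. Let $T$ be the set of forwarded requests. By \cref{lem:e}, $e_t(s_t)=0$ for every $t\in T$.

Fix a trajectory $O$, which the reader may take to be optimal for $s$. The analysis uses four quantities:
\[
Y=\sum_{t}c_t\min\{y_t,\ell_t\},\qquad W=w_n(O_n),\qquad E=\sum_{t\in T}\ell_t,\qquad
V=\sum_{i,t}\big|e_t(o_{i,t})-e_{t-1}(o_{i,t})\big|.
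\]
Here $Y$ is at most the serving cost of $O$ on the true sequence, and $W$ measures the cost of the surrogate. $\ALG$ moves a total distance of at most $2E$, and its distance to request $t$ is at most $2\ell_t$. We first show that, whichever requests are forwarded,
\begin{equation}\label{eq:variation}
E\le4kW\qquad\text{and}\qquad V\le2kW+6kM.
\end{equation}

\paragraph{The surrogate is cheap.}
As in~\cite{IMMR20}, we evaluate $O$ on $\hs$. Suppose that $O$ is far from a forwarded request $t$. Then either $O$ paid for all of $B_t$, or one of its pages was near $B_t$ and has since left. The danger is that one move of $O$ is blamed by many forwarded requests, at different places or different scales. The removal rule prevents this, and we obtain
\begin{equation}\label{eq:stability}
W\le13M+12Y/D+12\theta E.
\end{equation}
By \cref{eq:variation} and the choice of $\theta$, the last term is at most $W/2$ and can be absorbed.

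\paragraph{Waiting is cheap.}
The balls $B_t$ are small. A region that holds many pages of $O$ can therefore receive weight almost $D$ near each of them before anything is forwarded. A single forwarded request may then remove all of this weight from $P$, so charging the wait to $E$ would lose another factor of $k$. We charge it to $V$ instead, which counts the drop in uncertainty once for \emph{each} page of $O$ in the region. To do so, we cut the requests served by each page of $O$ into windows of weight about $D$. If the page stays almost still and close to its requests, then the uncertainty at the page must change substantially within the window.

\subsection{$\ALGB$, a version of $\ALG$ for clustering}
\label{sec:overview-batch}

When a set of points arrives, $\ALGB$ replaces the clustering cost by a weighted sum of distances, with weights that depend on the current uncertainties. It feeds the points to $\ALG$ in many passes of small weight and recomputes the weights before each pass. It then outputs the best configuration that it saw. The truncation at $\ell_t$ in the definition of $Y$ is what allows costs that are not norms of the distances.

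\section{The Analysis of $\ALG$}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every metric space, every $k\ge1$ and every $D\ge1$, $\ALG$ with unit weights is a deterministic algorithm for $k$-page migration of cost at most $3208\,k\cdot\OPT$. Step $t$ takes a number of arithmetic operations and distance queries that is polynomial in $k$ and $t$.
\end{theorem}

The dependence on $k$ is optimal on every metric space with more than $k$ points. Indeed, a $c$-competitive algorithm for $k$-page migration yields a $c$-competitive $k$-server algorithm as follows. Repeat the $j$-th request until some page is within distance $2^{-j}$ of it, and then send that page there and back. The repetitions end, because the optimal cost stays at most $D$ times the $k$-server optimum. The detours have total length at most $2$. Hence $c\ge k$ by the deterministic $k$-server lower bound~\cite{MMS90}.

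We derive \cref{thm:main} from a statement about weighted requests.

\begin{theorem}\label{thm:core}
For every sequence of requests with weights in $[0,D]$, $\ALG$ satisfies
\begin{equation}\label{eq:cover}
d(p,A_t)\le2e_t(p)\qquad\text{for all $p\in X$ and $t\ge0$}.
\end{equation}
Moreover, for every trajectory $O$:
\begin{enumerate}[(A)]
\item $D\sum_td(A_{t-1},A_t)\le208\,k\,(DM+Y)$.
\item $\sum_tc_t\ell_t\le1500\,k\,(DM+Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \cref{thm:main}]
Let $O_t$ be the configuration from which an optimal solution serves $s_t$. Under either convention of \cref{rem:order}, $DM+Y\le\OPT$. By \cref{eq:cover}, $d(s_t,A_{t-1})\le2\ell_t$. Also $d(s_t,A_t)\le2\ell_t$, because $A_t=A_{t-1}$ if $t\notin T$, and $d(s_t,A_t)\le2e_t(s_t)=0$ if $t\in T$. The total cost is therefore at most $(208+2\cdot1500)\,k\cdot\OPT$. By \cref{lem:e} and \cref{rem:compute}, step $t$ needs $O(t)$ minimum-cost matchings on $O(k+t)$ vertices.
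\end{proof}

\subsection{Establishing \cref{eq:variation}}

By \cref{lem:wf}(b), $w_t\ge w_{t-1}$ pointwise. Hence $F_t(p)$ and $G_t(p)$ are nondecreasing in $t$. The next lemma bounds their growth along a trajectory.

\begin{lemma}\label{lem:variation}
For every trajectory $O$ and for $H\in\{F,G\}$,
\[
\sum_{i=1}^k\sum_{t=1}^n\big(H_t(o_{i,t})-H_{t-1}(o_{i,t})\big)\le k\,w_n(O_n)+3kM.
\]
\end{lemma}
\begin{proof}
Let $M_i=\sum_tm_{i,t}$. Since $H_{t-1}$ is $k$-Lipschitz, $H_{t-1}(o_{i,t})\ge H_{t-1}(o_{i,t-1})-k\,m_{i,t}$. So the inner sum is at most $H_n(o_{i,n})-H_0(o_{i,0})+kM_i$.

The configuration $O_n$ contains $o_{i,n}$, so
\[
H_n(o_{i,n})\le w_n(O_n)-\sum_jd(o_{i,n},o_{j,n}).
\]
For all $C$ and $p$ we have $w_0(C)=d(A_0,C)\ge\sum_{x\in C}d(p,x)-\sum_{x\in A_0}d(p,x)$, so
\[
H_0(o_{i,0})\ge-\sum_jd(o_{i,0},o_{j,0}).
\]
Finally, $d(o_{i,0},o_{j,0})-d(o_{i,n},o_{j,n})\le M_i+M_j$. The inner sum is therefore at most $w_n(O_n)+2kM_i+M$. Summing over $i$ proves the lemma.
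\end{proof}

Since $e=G-F$, we have $|e_t-e_{t-1}|\le(F_t-F_{t-1})+(G_t-G_{t-1})$ pointwise. Thus \cref{lem:variation} gives $V\le2kW+6kM$.

To bound $E$, let $Q$ be the trajectory of an optimal $k$-server solution for the final sequence $\hs$, timed so that $s_t\in Q_t$ for all $t\in T$. Its total movement and $w_n(Q_n)$ both equal $\min_Cw_n(C)\le W$. For $t\in T$,
\[
\ell_t=e_{t-1}(s_t)-e_t(s_t)\le F_t(s_t)-F_{t-1}(s_t).
\]
The right-hand side is one of the terms in \cref{lem:variation} applied to $Q$ and $F$, and all of those terms are nonnegative. Hence $E\le4kW$, which establishes \cref{eq:variation}.

\subsection{The Moving Cost -- \cref{thm:core} (A)}

We first relate the configurations of $\ALG$ to the uncertainty.

\begin{lemma}\label{lem:follow}
\Cref{eq:cover} holds, and $\sum_td(A_{t-1},A_t)\le2E$.
\end{lemma}
\begin{proof}
For all $t$ and $C$ we have $w_t(C)\ge w_t(A_t)-\frac12d(A_t,C)$. For $t=0$ this holds because $w_0(A_0)=0$. For $t\in T$ it follows from the choice of $A_t$ and the triangle inequality. In all other steps, neither the work function nor the configuration changes. By \cref{lem:wf}(b),
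\[
e_t(p)\ge\min_{x\in A_t}\{w_t(A_t-x+p)+d(p,x)\}-w_t(A_t)\ge\tfrac12d(p,A_t).
\]
Next, for $t\in T$, the choice of $A_t$ and the definition of $\ell_t$ give
\[
w_t(A_t)+\tfrac12d(A_{t-1},A_t)\le w_t(A_{t-1})\le w_{t-1}(A_{t-1})+\ell_t.
\]
Sum over $t\in T$, and use $w_0(A_0)=0\le w_n(A_n)$.
\end{proof}

We now evaluate $O$ on the surrogate.

\begin{lemma}\label{lem:stability}
$\displaystyle\sum_{t\in T}\min\{y_t,\ell_t/12\}\le\theta E+Y/D+M$.
\end{lemma}
\begin{proof}
Let $t\in T$ and $\tau\in B_t$. The uncertainty is $2$-Lipschitz, so
\[
e_{t-1}(s_\tau)\ge(1-2\theta)\ell_t\qquad\text{and}\qquad e_t(s_\tau)\le2\theta\ell_t.
\]
Thus $\tau$ is removed from $P$ in step $t$, and the sets $B_t$ for $t\in T$ are disjoint. Since $\tau$ was not removed earlier, $\ell_\tau\ge\frac12e_{t-1}(s_\tau)\ge\ell_t/12$. Let $\tau(t)$ be an element $\tau\in B_t$ with the smallest $y_\tau$. As $B_t$ has weight at least $D$,
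\begin{equation}\label{eq:witness}
\sum_{t\in T}\min\{y_{\tau(t)},\ell_t/12\}\le\frac1D\sum_{t\in T}\sum_{\tau\in B_t}c_\tau\min\{y_\tau,\ell_\tau\}\le\frac YD.
\end{equation}

Fix $t\in T$, and let $i$ be the page that serves $\tau(t)$. For $\tau(t)\le u\le t$, put $g_u=\min\{d(s_t,o_{i,u}),\ell_t/12\}$. Then
\[
g_{\tau(t)}\le\theta\ell_t+\min\{y_{\tau(t)},\ell_t/12\}\qquad\text{and}\qquad g_t\ge\min\{y_t,\ell_t/12\}.
\]
Say that $t$ \emph{charges} the pair $(i,u)$ if $\tau(t)<u\le t$ and $d(s_t,o_{i,u-1})<\ell_t/12$. If $t$ charges $(i,u)$, then $g_u-g_{u-1}\le m_{i,u}$. For the other $u$ in this range, $g_u\le g_{u-1}$. Therefore
\begin{equation}\label{eq:charge}
\min\{y_t,\ell_t/12\}\le\theta\ell_t+\min\{y_{\tau(t)},\ell_t/12\}+\sum_{(i,u)\text{ charged by }t}m_{i,u}.
\end{equation}

We claim that no pair is charged twice. Suppose that $t<t'$ both charge $(i,u)$. Let $x=s_{\tau(t')}$ and $\Delta=d(x,s_t)$. Going from $x$ to $s_t$ through $s_{t'}$ and $o_{i,u-1}$ shows that
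\begin{equation}\label{eq:delta}
\Delta<\theta\ell_{t'}+\ell_{t'}/12+\ell_t/12.
\end{equation}
We have $\tau(t')<u\le t<t'$, and $\tau(t')$ is still pending when step $t'$ begins. So the numbers $e_{t-1}(x)$, $e_t(x)$ and $e_{t'-1}(x)$ are within a factor of two of each other. Since $e_t(s_t)=0$, we have $e_t(x)\le2\Delta$, and the other two numbers are at most $4\Delta$. The Lipschitz property now gives
\[
\ell_t\le e_{t-1}(x)+2\Delta\le6\Delta,\qquad
\ell_{t'}\le e_{t'-1}(x)+2\theta\ell_{t'}\le4\Delta+2\theta\ell_{t'}.
\]
As $\theta\le1/96$, the second bound implies $\ell_{t'}\le5\Delta$. Then \cref{eq:delta} yields $\Delta<\frac{45}{96}\Delta+\frac12\Delta\le\Delta$, a contradiction.

The lemma follows by summing \cref{eq:charge} over $t\in T$ and applying \cref{eq:witness} and the claim.
\end{proof}

By \cref{lem:wf}(a), $w_{t-1}(O_t)-w_{t-1}(O_{t-1})\le\sum_im_{i,t}$. The difference $w_t(O_t)-w_{t-1}(O_t)$ is zero for $t\notin T$. For $t\in T$, it is at most $2y_t$ by \cref{lem:wf}(b), and at most $\ell_t$ by \cref{def:e}. Since $w_0(O_0)=0$,
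\[
W\le M+\sum_{t\in T}\min\{2y_t,\ell_t\}\le M+12\sum_{t\in T}\min\{y_t,\ell_t/12\}.
\]
Together with \cref{lem:stability}, this proves \cref{eq:stability}. By \cref{eq:variation}, $12\theta E\le48k\theta W=W/2$. Hence
\begin{equation}\label{eq:W}
DW\le26\,DM+24\,Y.
\end{equation}
By \cref{lem:follow}, the moving cost of $\ALG$ is at most $2DE\le8kDW\le208\,k\,(DM+Y)$. This proves \cref{thm:core}~(A).

\subsection{The Serving Cost -- \cref{thm:core} (B)}

Let $\gamma=\theta/6=1/(576k)$. Call request $t$ \emph{far} if $y_t\ge\gamma\ell_t$, and \emph{near} otherwise. Near requests have positive level.

\paragraph{Far requests.}
A far request satisfies $\ell_t\le\min\{y_t,\ell_t\}/\gamma$. So far requests contribute at most $576\,kY$ to $\sum_tc_t\ell_t$.

\paragraph{Near requests.}
Fix a page $i$ of $O$ and write $o_u=o_{i,u}$. Scan the near requests served by $i$ from the last to the first, and close a \emph{window} as soon as its weight reaches $D$. This produces \emph{full} windows, each of weight in $[D,2D)$, and possibly one \emph{initial} window of weight less than $D$.

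The \emph{span} of a full window is the interval of steps from its first request to its last. The span of the initial window runs from step $1$ to its last request. The spans are disjoint. For a window $J$ with span $[a,b]$, let
\[
M_J=\sum_{u=a}^bm_{i,u},\qquad V_J=\sum_{u=a}^b|e_u(o_u)-e_{u-1}(o_u)|.
\]

\begin{lemma}\label{lem:window}
Every request of a window $J$ has level at most $M_J/\gamma+3V_J$.
\end{lemma}
\begin{proof}
Let $\ell>0$ be the largest level in $J$. Consider the sequence
\begin{equation}\label{eq:seq}
e_{a-1}(o_{a-1}),\ e_{a-1}(o_a),\ e_a(o_a),\ e_a(o_{a+1}),\ \dots,\ e_{b-1}(o_b),\ e_b(o_b).
\end{equation}
Since the uncertainty is $2$-Lipschitz, any two of its terms differ by at most $V_J+2M_J$.

If $J$ is the initial window, the first term is $e_0(o_0)=0$. For $t\in J$ of level $\ell$, we get $\ell\le e_{t-1}(o_t)+2y_t\le V_J+2M_J+2\gamma\ell$. This implies the bound.

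Now let $J$ be full, and suppose that the bound fails. Then $M_J<\gamma\ell$ and $V_J<\ell/3$. Every $s_\tau$ with $\tau\in J$ is within distance $y_\tau+M_J<2\gamma\ell$ of each of $o_{a-1},\dots,o_b$. So each of the numbers
\begin{equation}\label{eq:numbers}
e_u(s_\tau),\qquad\tau\in J,\quad a-1\le u\le b,
\end{equation}
is within $4\gamma\ell$ of a term of \eqref{eq:seq}. Any two of these numbers therefore differ by at most $\ell/3+10\gamma\ell<\ell/2$. One of them equals $\ell$. Hence they all exceed $\ell/2$, and the largest is less than twice the smallest.

It follows that no request of $J$ is removed from $P$ before step $b$, and that $\ell_b>\ell/2$. Moreover, every $\tau\in J$ satisfies
\[
d(s_\tau,s_b)\le y_\tau+M_J+y_b<3\gamma\ell<6\gamma\ell_b=\theta\ell_b.
\]
Thus $J\subseteq B_b$. Since $J$ has weight at least $D$, request $b$ is forwarded. But then $e_b(s_b)=0$, although all the numbers in \eqref{eq:numbers} exceed $\ell/2$.
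\end{proof}

\paragraph{Combining the two bounds.}
Every window has weight less than $2D$. We sum \cref{lem:window} over all windows of all pages, and then apply \cref{eq:variation,eq:W}:
\[
\sum_{t\text{ near}}c_t\ell_t\le2D\,(M/\gamma+3V)\le1188\,kDM+12\,kDW\le1500\,kDM+288\,kY.
\]
Adding the far requests gives $\sum_tc_t\ell_t\le1500\,kDM+864\,kY$. This proves \cref{thm:core}~(B).

\section{General Serving Costs}
\label{sec:general}

We now let each round present a more general cost function $f$ on configurations. The algorithm sees $f$, moves to a configuration $C$ at $D$ times the distance, and pays $f(C)$.

\begin{theorem}\label{thm:general}
For every metric space and each of the following classes of cost functions, there is a deterministic online algorithm of cost $O(k)\cdot\OPT$. The hidden constant is absolute, and all the data defining $f$ may change from round to round.
\begin{enumerate}[(A)]
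\item $f(C)=h(d(r,C))$, where $r\in X$ and $h:[0,\infty)\to[0,\infty)$ is concave and nondecreasing with $h(0)=0$.
\item $f(C)=\|(d(r,C))_{r\in R}\|$, where $R$ is a finite multiset of points and the norm is monotone, i.e., $0\le y\le y'$ implies $\|y\|\le\|y'\|$.
\item $f(C)=\min\|(\rho_1,\dots,\rho_k)\|_q$, where $1\le q<\infty$ and the minimum is over all radii $\rho_i\ge0$ for which the closed balls around the $k$ points of $C$ cover a given finite set $R$.
\end{enumerate}
\end{theorem}

Each class contains $k$-page migration, so the ratio is optimal up to a constant factor. In the proofs, we choose the weights online as a function of the levels. This is allowed, because \cref{thm:core} holds for every weighted sequence.

\subsection{Concave Costs -- \cref{thm:general} (A)}

Let round $t$ present the point $s_t$ and the function $h_t$. Run $\ALG$ with weight $c_t=\min\{D,h_t(\ell_t)/\ell_t\}$, or with $c_t=0$ if $\ell_t=0$. By concavity and monotonicity, $c_t\min\{y_t,\ell_t\}\le h_t(y_t)$. So an optimal trajectory satisfies $DM+Y\le\OPT$.

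If $\ell_t=0$ or request $t$ is forwarded, then $s_t\in A_t$ by \cref{eq:cover}, and serving is free. Otherwise $c_t<D$, and serving costs at most $h_t(2\ell_t)\le2h_t(\ell_t)=2c_t\ell_t$. By \cref{thm:core}, the total cost is at most $3208\,k\cdot\OPT$.

\subsection{Algorithm $\ALGB$}

The other two parts follow from one reduction.

\begin{definition}[Linearizable costs]\label{def:lin}
Let $f$ be a cost function, given together with a finite multiset $R$ of points and a number $K$. We call $f$ \emph{$\beta$-linearizable} if for every $\lambda\in\mathbb R_{\ge0}^R$ there are weights $z\in\mathbb R_{\ge0}^R$ with $\sum_rz_r\le K$ such that
\begin{enumerate}[(i)]
\item $f(C)\le\beta\sum_rz_r\lambda_r$ for every $C$ with $d(r,C)\le2\lambda_r$ for all $r\in R$, and
\item $\sum_rz_r\min\{d(r,C),\lambda_r\}\le f(C)$ for every $C$.
\end{enumerate}
\end{definition}

$\ALGB$ simulates a single run of $\ALG$ over all rounds. At the start of a round, let $\Pi$ be the total pending weight, and choose a positive integer $N\ge(\Pi+2K)/D$. The round consists of $2N$ \emph{passes}. In each pass, $\ALGB$ sets $\lambda_r$ to the current uncertainty of $r$ for all $r\in R$, and takes the weights $z$ from \cref{def:lin}. It feeds the points $r\in R$ to $\ALG$ one by one, with weights $z_r/N\le D$. The pass stops as soon as a request is forwarded.

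Call a pass \emph{quiet} if nothing is forwarded in it. Among the quiet passes of the round, $\ALGB$ picks one with the smallest $\sum_rz_r\lambda_r$, and outputs the configuration that $\ALG$ had during that pass. The simulation is not rewound.

\begin{lemma}\label{lem:batch}
If all cost functions are $\beta$-linearizable, then $\ALGB$ has cost at most $(416+3000\beta)\,k\cdot\OPT$.
\end{lemma}
\begin{proof}
A round feeds total weight at most $2K$. As shown in the proof of \cref{lem:stability}, forwarding a request $t$ removes all of $B_t$ from $P$, which is weight at least $D$. So at most $N$ requests are forwarded in the round, and at least $N$ passes are quiet.

The uncertainty changes only when a request is forwarded. Hence each point $r$ that is fed in a pass has level exactly $\lambda_r$, and a quiet pass contributes $\frac1N\sum_rz_r\lambda_r$ to $\sum_tc_t\ell_t$. By \cref{eq:cover} and property~(i), the serving cost of $\ALGB$ in a round is at most $\beta$ times the contribution of that round to $\sum_tc_t\ell_t$. The output configurations form a subsequence of $A_0,A_1,\dots$, so $\ALGB$ moves no more than $\ALG$.

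Let $O$ be the trajectory that stays, throughout each round, in the configuration $C^*$ used by an optimal solution in that round. By property~(ii), each pass contributes at most $f(C^*)/N$ to $Y$. Hence $DM+Y\le2\,\OPT$, and \cref{thm:core} completes the proof.
\end{proof}

\subsection{Norms of Distances -- \cref{thm:general} (B)}

Given $\lambda$, choose a supporting functional $v$ of the norm at $\lambda$. That is, $\langle v,\lambda\rangle=\|\lambda\|$ and $\langle v,y\rangle\le\|y\|$ for all $y$. Put $z_r=\max\{v_r,0\}$. Then $\langle z,\lambda\rangle\ge\|\lambda\|$, so monotonicity gives (i) with $\beta=2$.

For $y\ge0$, let $y'$ be $y$ with the coordinates where $v_r<0$ set to zero. Then $\langle z,y\rangle=\langle v,y'\rangle\le\|y'\|\le\|y\|$. This gives (ii), and it shows that we may take $K=\|(1,\dots,1)\|$. The result follows from \cref{lem:batch}.

\subsection{Norms of Radii -- \cref{thm:general} (C)}

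We show that $f$ is $8$-linearizable with $K=|R|$. Given $\lambda$, let $R^+=\{r:\lambda_r>0\}$. Points outside $R^+$ get weight zero. They belong to every configuration considered in (i), so they are covered for free. We may therefore assume that $R^+\neq\emptyset$. Let $\alpha\in\mathbb R_{\ge0}^{R^+}$ maximize $\sum_r\alpha_r$ subject to
\begin{equation}\label{eq:lp}
\sum_{r\in U}\frac{\alpha_r}{\max\{\lambda_r,\diam U\}^q}\le1\qquad\text{for all nonempty }U\subseteq R^+.
\end{equation}
Call $U$ \emph{tight} if equality holds. By maximality, every $r\in R^+$ lies in a tight set. Define
\[
\Lambda=\Big(\sum_r\alpha_r\Big)^{1/q}>0,\qquad z_r=\frac{\alpha_r}{2\lambda_r\Lambda^{q-1}}.
\]
Then $\sum_rz_r\lambda_r=\Lambda/2$. Since $\alpha_r\le\lambda_r^q$ and $\alpha_r\le\Lambda^q$, we have $\alpha_r\le\lambda_r\Lambda^{q-1}$, and so $z_r\le1$.

\paragraph{Property (i).}
Scan the tight sets in order of nonincreasing diameter, and keep each one that is disjoint from all sets kept so far. For a kept set $U$, let $r_U$ be a point of $U$ with the smallest $\lambda_r$, and put $\sigma_U=\max\{\lambda_{r_U},\diam U\}$. Tightness gives $\sigma_U^q\le\sum_{r\in U}\alpha_r$. The kept sets are disjoint, so $\sum_U\sigma_U^q\le\Lambda^q$.

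Every $r\in R^+$ lies in a tight set that meets a kept set $U$ of at least the same diameter. For this $U$ we have $d(r,r_U)\le2\sigma_U$. Now let $C$ be as in (i). It has a point within distance $2\sigma_U$ of $r_U$, and we give that point radius $4\sigma_U$. A point that is chosen several times takes the largest of its radii, and a point that is never chosen takes radius zero. These balls cover $R$, so $f(C)\le4\Lambda=8\sum_rz_r\lambda_r$.

\paragraph{Property (ii).}
Let $C$ be arbitrary, with optimal radii $\rho_1,\dots,\rho_k$. Partition $R^+$ into sets $U_1,\dots,U_k$ such that $U_i$ lies in the $i$-th ball. For $r\in U_i$ we have $d(r,C)\le\rho_i$ and $\diam U_i\le2\rho_i$, and therefore
\[
\xi_r:=\frac{\min\{d(r,C),\lambda_r\}}{\lambda_r}\le\frac{2\rho_i}{\max\{\lambda_r,\diam U_i\}}.
\]
By \cref{eq:lp}, $\sum_r\alpha_r\xi_r^q\le\sum_i(2\rho_i)^q=(2f(C))^q$. H\"older's inequality now gives
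\[
\sum_rz_r\min\{d(r,C),\lambda_r\}=\frac{\sum_r\alpha_r\xi_r}{2\Lambda^{q-1}}\le\frac12\Big(\sum_r\alpha_r\xi_r^q\Big)^{1/q}\le f(C).
\]
Together with \cref{lem:batch}, this completes the proof of \cref{thm:general}.

\begin{thebibliography}{BBKTW94}

\bibitem[ABF93]{ABF93}
B.~Awerbuch, Y.~Bartal, and A.~Fiat.
Competitive distributed file allocation. In \emph{STOC}, 1993.

\bibitem[BBKTW94]{BBKTW94}
S.~Ben-David, A.~Borodin, R.~Karp, G.~Tardos, and A.~Wigderson.
On the power of randomization in on-line algorithms. \emph{Algorithmica}, 11, 1994.

\bibitem[BBM17]{BBM17}
M.~Bienkowski, J.~Byrka, and M.~Mucha.
Dynamic beats fixed: On phase-based algorithms for file migration. In \emph{ICALP}, 2017.

\bibitem[BCI01]{BCI01}
Y.~Bartal, M.~Charikar, and P.~Indyk.
On page migration and other relaxed task systems. \emph{Theoretical Computer Science}, 268(1):43--66, 2001. Preliminary version in \emph{SODA}, 1997.

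\bibitem[BIN14]{BIN14}
E.~Bittner, C.~Imreh, and J.~Nagy-Gy\"orgy.
The online $k$-server problem with rejection. \emph{Discrete Optimization}, 13, 2014.

\bibitem[BRS21]{BRS21}
S.~Bubeck, Y.~Rabani, and M.~Sellke.
Online multiserver convex chasing and optimization. In \emph{SODA}, pages 2093--2104, 2021.

\bibitem[BS89]{BS89}
D.~L. Black and D.~D. Sleator.
Competitive algorithms for replication and migration problems. Technical Report CMU-CS-89-201, Carnegie Mellon University, 1989.

\bibitem[Bur96]{Bur96}
W.~R. Burley.
Traversing layered graphs using the work function algorithm. \emph{Journal of Algorithms}, 20, 1996.

\bibitem[CHM26]{CHM26}
C.~Coester, Y.~Huang, and M.~Mitzenmacher.
Competitive online clustering with movement cost. arXiv:2610.22824, 2026.

\bibitem[CKPV91]{CKPV91}
M.~Chrobak, H.~Karloff, T.~Payne, and S.~Vishwanathan.
New results on server problems. \emph{SIAM Journal on Discrete Mathematics}, 4, 1991.

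\bibitem[CKZ26]{CKZ26}
C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski.
The $k$-server conjecture is true. arXiv:2609.15979, 2026.

\bibitem[CL92]{CL92}
M.~Chrobak and L.~L. Larmore.
The server problem and on-line games. In \emph{On-Line Algorithms}, DIMACS Series, volume~7, 1992.

\bibitem[CP04]{CP04}
M.~Charikar and R.~Panigrahy.
Clustering to minimize the sum of cluster diameters. \emph{Journal of Computer and System Sciences}, 68, 2004.

\bibitem[FKK+21]{FKK21}
D.~Fotakis, L.~Kavouras, P.~Kostopanagiotis, P.~Lazos, S.~Skoulakis, and N.~Zarifis.
Reallocating multiple facilities on the line. \emph{Theoretical Computer Science}, 858, 2021.

\bibitem[FKMM19]{FKMM19}
B.~Feldkord, T.~Knollmann, M.~Malatyali, and F.~Meyer auf der Heide.
Managing multiple mobile resources. arXiv:1907.09834, 2019.

\bibitem[IMMR20]{IMMR20}
P.~Indyk, F.~Mallmann-Trenn, S.~Mitrovi\'c, and R.~Rubinfeld.
Online page migration with ML advice. arXiv:2006.05028, 2020.

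\bibitem[Kou99]{Kou99}
E.~Koutsoupias.
Weak adversaries for the $k$-server problem. In \emph{FOCS}, pages 444--449, 1999.

\bibitem[KP95]{KP95}
E.~Koutsoupias and C.~H. Papadimitriou.
On the $k$-server conjecture. \emph{Journal of the ACM}, 42, 1995.

\bibitem[MMS90]{MMS90}
M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator.
Competitive algorithms for server problems. \emph{Journal of Algorithms}, 11, 1990.

\bibitem[OAI26]{OAI26}
OpenAI.
Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, \url{github.com/openai/math}, September 2026.

\bibitem[Wes94]{Wes94}
J.~Westbrook.
Randomized algorithms for multiprocessor page migration. \emph{SIAM Journal on Computing}, 23, 1994.

\end{thebibliography}

\end{document}
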